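# Matching Regular Patterns under Hamming Distance: Faster Algorithms and Tight Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A regular pattern is a string of terminal letters and pairwise distinct variables. Gawrychowski, Manea and Siemer showed that $O(n\Delta)$ time suffices to decide whether such a pattern matches a word of length $n$ with at most $\Delta$ mismatches. For patterns with $p\le\Delta$ variables, we give a deterministic algorithm running in time $\tilde O(np^{1-\gamma}\Delta^{\gamma})$, for an absolute constant $\gamma<1/2$. This is new even for two variables: we obtain a polynomial improvement of Abrahamson's square-root bound for text-to-pattern Hamming distances. Without fast matrix multiplication we achieve $\tilde O(n\sqrt{p\Delta})$, which is conditionally optimal among combinatorial algorithms throughout the range of the parameters. Finally, we reach $\tilde O(np^{1+\varepsilon})$ when $p\ge\Delta^{4/5}$, and already when $p\ge\sqrt\Delta$ if the word is long. This matches a lower bound from Orthogonal Vectors.

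## 1 Introduction

A *pattern* is a string over terminal letters and variables. It matches a word if some substitution of words for its variables produces that word. Deciding this is NP-complete [Ang80], but it takes linear time for *regular* patterns, in which no variable is repeated.

Gawrychowski, Manea and Siemer [GMS21] introduced the approximate problem $\mathtt{MisMatch}_{\mathtt{Reg}}$, where up to $\Delta$ mismatches are allowed, and solved it in $O(n\Delta)$ time. They later treated edit distance [GMS22]. Their matching conditional lower bound uses instances in which both $\Delta$ and the number $p$ of variables are close to $n$. They asked what happens for few variables.

With two variables, the problem is classical string matching with mismatches. All distances between a word of length $\lambda$ and the factors of a text of length $n$ can be computed in $\tilde O(n\sqrt\lambda)$ time [Abr87], and those below $\Delta$ in $\tilde O(n\sqrt\Delta)$ time [ALP04]. Later work gave the trade-off $\tilde O(n+n\Delta/\sqrt\lambda)$ [GU18] and removed logarithmic factors [CJVX23]. To our knowledge, the exponent $1/2$ has not been improved since 1987; see [Uzn26b] for the recent state of the art. Running these algorithms once per terminal factor of a regular pattern takes $\tilde O(np\sqrt\Delta)$ time.

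**Our Contribution.** Table 1 lists our results. All algorithms are deterministic.

*Table 1. Bounds for $p\le\Delta$, without polylogarithmic factors. Here $\gamma<1/2$ is a constant, $\varepsilon>0$ is arbitrary, and $c$ depends on $\varepsilon$. The lower bounds are conditional (Theorem 4.10).*

| Setting | Previous | New | Lower bound |
|---|---|---|---|
| all inputs | $n\min(\Delta,p\sqrt\Delta)$ | $np^{1-\gamma}\Delta^\gamma$ (Thm. 4.3) | $np$ |
| combinatorial algorithms | $n\min(\Delta,p\sqrt\Delta)$ | $n\sqrt{p\Delta}$ (Thm. 4.3) | matching |
| $p\ge\Delta^{4/5}$ | $n\Delta$ | $np^{1+\varepsilon}$ (Thm. 4.4) | matching |
| $p\ge\sqrt\Delta$, $n\ge\Delta^c$ | $n\Delta$ | $np^{1+\varepsilon}$ (Thm. 4.7) | matching |
| $p\le\sqrt\Delta$, $n\ge\Delta^c$ | $np\sqrt\Delta$ | $np^{1/11}\Delta^{5/11+\varepsilon}$ (Thm. 4.7) | $np$ |

For $p\ge\Delta$ we show that $O(n\Delta)$ is conditionally optimal at every polynomial size of $\Delta$. So the bound of [GMS21] can be improved polynomially exactly when $p$ is polynomially smaller than $\Delta$. The exponent $4/5$ uses the preprint [Uzn26a]; with [VXXZ24] instead, it becomes $0.862$. No other upper bound depends on that preprint.

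Section 3 computes all text-to-pattern Hamming distances in $O(n\lambda^\beta)$ time for a constant $\beta<1/2$. It combines the non-rigidity of Fourier matrices [DL20] with rectangular matrix multiplication [LR83]. Section 4 treats regular patterns and ends with the lower bounds.

Several ideas come from earlier work.

- Theorem 3.2 and Lemma 4.5 split a tensor power into small tables and a part evaluated on demand. This strategy underlies the recent algorithms for 3SUM and APSP [AV26, CIMY26], and is related to the non-rigidity of Kronecker powers [Alm21].
- The cancellations in Lemma 4.5 are in the style of Schönhage [Sch81].
- Counting mismatches only up to the budget that is still useful appears in [GMS21].
- We use the heavy and light letters of [Abr87] and the approximate periods of [CFPSS16, GU18].
- The gadget of Lemma 4.9 adapts a construction attributed to Indyk (see [GU18]).

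**Future Work.** The natural target is time $np\,\Delta^{o(1)}$, up to logarithmic factors, on all inputs. Theorem 4.10(iii) rules this out under the $k$-Clique hypothesis, unless the matrix multiplication exponent $\omega$ is $2$. We do not determine the optimal exponent of unrestricted algorithms for $p<\sqrt\Delta$, nor for $p<\Delta^{4/5}$ when the word is short. Our $\gamma$ is very close to $1/2$ and our $c$ is very large. It would be interesting to improve both.

## 2 Preliminaries

We write $w[i:j]$ for a factor of $w$, $d_{\mathtt{HAM}}$ for the Hamming distance, and $[t]=\{1,\dots,t\}$. For a pattern $\alpha$, let $d_{\mathtt{HAM}}(\alpha,w)$ be the least distance from $w$ to a word of the same length obtained from $\alpha$ by substitution. Variables may be replaced by the empty word.

> $\mathtt{MisMatch}_{\mathtt{Reg}}$
> **Input:** A regular pattern $\alpha$ with $p$ variables, a word $w$ with $|w|=n\ge|\alpha|$, and an integer $\Delta\le n$.
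> **Question:** Is $d_{\mathtt{HAM}}(\alpha,w)\le\Delta$?

The problem $\mathtt{MinMisMatch}_{\mathtt{Reg}}$ asks for $d_{\mathtt{HAM}}(\alpha,w)$ itself. A terminal prefix or suffix of $\alpha$ has a forced alignment, and adjacent variables can be merged. Hence we assume that
$$\alpha=x_1u_1x_2\cdots x_Mu_Mx_{M+1},\qquad 1\le M<p,$$
where the *pieces* $u_i$ are terminal words of lengths $\lambda_i\ge1$, with $\sum_i\lambda_i\le n$.

We use a word RAM with logarithmic word size and an integer alphabet. The notation $\tilde O$ hides polylogarithmic factors in the input length. As usual, *combinatorial* is an informal term that excludes fast matrix multiplication but allows the FFT.

**Fact 2.1.** Let $|u|=\lambda\le N=|v|$, and put $H(e)=d_{\mathtt{HAM}}(u,v[e-\lambda+1:e])$. The following can be computed deterministically and combinatorially.

- (a) All values $\min(H(e),k)$, in $\tilde O(N+Nk/\sqrt\lambda)$ time [GU18].
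- (b) Values $\tilde H(e)$ with $H(e)\le\tilde H(e)\le2H(e)$ for all $e$, in $\tilde O(N)$ time [Kar93].
- (c) Any single value $\min(H(e),k)$, in $O(k+1)$ time after $\tilde O(N)$ preprocessing [LV86].

**Fact 2.2.** The following bounds are achieved by recursive bilinear algorithms over $\mathbb Q$.

- (a) For every $\eta>0$ there is $\nu\ge1$ such that, whenever $y\ge z^\nu$, products of shapes $(z\times y)(y\times z)$ and $(y\times z)(z\times z)$ take $O(yz^{1+\eta})$ operations. This restates $\lim_{\nu\to\infty}(\omega(1,\nu,1)-\nu)=1$ [LR83].
- (b) A product of shape $(x\times x^\mu)(x^\mu\times x)$ takes $x^{2+o(1)}$ operations for $\mu=0.321$ [VXXZ24], and for $\mu=1/2$ [Uzn26a].

A complex matrix is *$(s,r)$-decomposable* if it is the sum of a matrix of rank at most $r$ and a matrix with at most $s$ nonzero entries in each row and column. Let $F_q=(e^{2\pi\mathrm i jk/q})_{0\le j,k<q}$ be the Fourier matrix.

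**Fact 2.3** ([DL20])**.** There are $c_1,c_2>0$ such that, for every $\theta>0$ and all sufficiently large $q$, the matrix $F_q$ is $\big(q^\theta,\;q/\exp(\theta^{c_1}(\log q)^{c_2})\big)$-decomposable.

## 3 Matching a Single Word with Mismatches

The rank saving in Fact 2.3 is subpolynomial. We first amplify it.

**Lemma 3.1.** There is $g\in(0,1]$ such that $F_b$ is $(b^{1/20},b^{1-g})$-decomposable for all sufficiently large $b$.

*Proof.* Let $\theta=1/120$. By Fact 2.3, fix an even $q$ such that $4q^{4\theta}\le(q/2)^{5\theta}$ and $F_q=S+L$ is a $(q^\theta,q/16^{1/\theta})$-decomposition, with $S$ sparse. Given $b$, let $t$ be minimal with $(q/2)^t\ge b$.

Expand $F=F_q^{\otimes t}$ into $2^t$ Kronecker products of $S$ and $L$. A product with fewer than $\theta t$ factors $L$ has at most $q^{2\theta t}$ nonzero entries per row and column. Every other product has rank at most $(q/16)^t$. Thus $F=S'+L'$ is an $(s,r)$-decomposition, with $s=(2q^{2\theta})^t$ and $r=(q/8)^t$. For every diagonal matrix $D$,
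$$FDF=S'DS'+(L'DF+S'DL')$$
is therefore $(s^2,2r)$-decomposable.

The entry $(x,y)$ of $FDF$ is $\varphi(x+y)$, where $\varphi$ is the Fourier transform of the diagonal of $D$. So every function $\varphi:\mathbb Z_q^t\to\mathbb C$ arises in this way. For $0\le j<b$, let $x(j)\in\mathbb Z_q^t$ be the vector of digits of $j$ in base $q/2$. No coordinate of $x(j)+x(k)$ wraps around, so this vector determines $j+k$. Hence every $b\times b$ matrix whose entry $(j,k)$ depends only on $j+k$ is a submatrix of some $FDF$.

After scaling rows and columns, $F_b$ is such a matrix. Indeed, with $\zeta=e^{\pi\mathrm i/b}$, its entries are $\zeta^{-j^2}\zeta^{(j+k)^2}\zeta^{-k^2}$. So $F_b$ is $(s^2,2r)$-decomposable.

Put $g=1/\log_2q$. We have $(q/2)^t\le qb$ and $4^t\ge b^{2g}$. For large $b$ this gives $s^2\le(qb)^{5\theta}\le b^{1/20}$ and $2r\le2qb\,4^{-t}\le b^{1-g}$. ∎

**Theorem 3.2.** There is a constant $\beta<1/2$ such that the Hamming distances between a word $u$ of length $\lambda$ and all factors of length $\lambda$ of a word $v$ can be computed deterministically in $O(|v|\lambda^\beta)$ time.

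*Proof.* By cutting $v$ into overlapping factors, we may assume $|v|\le2\lambda$. We may also assume that $\lambda$ exceeds a suitable constant.

**Parameters.** Take $g$ from Lemma 3.1, and take $\nu$ from Fact 2.2(a) for $\eta=g/4$. Put $\theta=1/(20\nu)$ and $\delta=g\theta/10$. Fix an even constant $b$ to which Lemma 3.1 applies and for which $\kappa=1/\log_2(b/2)\le\delta/2$. Write
$$F_b=S+YZ,$$
where $S$ has at most $b^{1/20}$ nonzero entries per column, $Y$ is $b\times\rho$, $Z$ is $\rho\times b$, and $\rho\le b^{1-g}$.

Let $t$ be minimal with $(b/2)^t>2\lambda$. Put $h=\lceil\theta t\rceil$ and $G=\mathbb Z_b^t$. Then
$$2^t=O(\lambda^\kappa),\qquad \lambda\le|G|=O(\lambda^{1+\kappa}),\qquad b^h=\Theta(|G|^\theta).$$

**Reduction to convolutions.** Call a letter *heavy* if it occurs more than $\lambda^{1/2-\delta}$ times in $u$. We enumerate the matches of all other letters in $O(\lambda^{3/2-\delta})$ time. There are at most $\sigma=\lceil\lambda^{1/2+\delta}\rceil$ heavy letters. Adding unused letters, we assume there are exactly $\sigma$.

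Let $x(j)\in G$ be the digit vector of $j$ in base $b/2$. For a heavy letter $c$, let $P_c$ and $T_c$ be the indicator vectors of
$$\{x(\lambda-j):u[j]=c\}\quad\text{and}\quad\{x(j):v[j]=c\}.$$
Together, these vectors have $O(\lambda)$ nonzero entries. Since digit sums do not wrap around, the number of heavy matches at end position $e$ is the sum of the entries of the convolution $\sum_cP_c*T_c$ over all $y\in G$ with $\sum_dy_d(b/2)^{d-1}=e$.

Let $F=F_b^{\otimes t}$. Its inverse can be applied one coordinate at a time, in $O(t|G|)$ operations. So it suffices to compute $\sum_c(FP_c)\odot(FT_c)$, where $\odot$ is the entrywise product.

**Splitting the transform.** Expand $F=(S+YZ)^{\otimes t}$. Let $F^0$ be the sum of the terms with fewer than $h$ factors $YZ$. It has at most $2^tb^hb^{t/20}$ nonzero entries per column. Group the other terms by the set $A$ of the first $h$ coordinates that carry $YZ$. This gives
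$$F=F^0+\sum_{A\subseteq[t],\,|A|=h}F^A.$$
Here $F^A$ is the Kronecker product with factor $YZ$ on $A$, factor $S$ on the other coordinates below $\max A$, and factor $F_b$ above $\max A$. Write $F^A=Y^AZ^A$, where $Y^A$ has $Y$ on $A$ and identities elsewhere, and $Z^A$ is $F^A$ with each $YZ$ replaced by $Z$.

We compute all *tables* $Z^AP_c$ and $Z^AT_c$. Each has $b^{t-h}\rho^h\le|G|b^{-gh}$ entries. To obtain a table, first apply the factors $Z$ directly to each nonzero input entry. Then apply the remaining factors one coordinate at a time. In total this takes
$$\tilde O\big(2^t(\lambda b^h+\sigma|G|b^{-gh})\big)$$
operations. An entry of $F^AP_c$ or $F^AT_c$ is a linear combination of $\rho^h$ table entries.

We evaluate the three parts of the identity
$$\sum_cFP_c\odot FT_c=\sum_cF^0P_c\odot FT_c+\sum_c(F-F^0)P_c\odot F^0T_c+\sum_{A,A'}\sum_cF^AP_c\odot F^{A'}T_c.$$

**The first two parts.** List the $O(\lambda2^tb^hb^{t/20})$ nonzero entries of all vectors $F^0P_c$ and $F^0T_c$, and sort them. For each of them, obtain the corresponding entry of the other factor from these lists and the tables, in $\tilde O(2^tb^h)$ operations. The total is $\tilde O(\lambda4^tb^{2h}b^{t/20})$.

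**The third part.** Fix $A,A'$ and put $J=A\cup A'$. Fix also the values of the coordinates outside $J$. This leaves
$$z=b^{|J|-h}\rho^h\le b^{2h}$$
entries in each table $Z^AP_c$, and equally many in each table $Z^{A'}T_c$. For every pair of such entries, we compute the sum over $c$ of their products. This is a matrix product of shape $(z\times\sigma)(\sigma\times z)$.

Since $z^\nu=O(\lambda^{4\theta\nu})=O(\lambda^{1/5})$, we have $z^\nu\le\sigma$, and Fact 2.2(a) applies. Over all values of the coordinates outside $J$, the cost is
$$O\big(b^{t-|J|}\sigma z^{1+g/4}\big)=O\big(\sigma|G|b^{-gh/2}\big).$$
Each entry of $\sum_cF^AP_c\odot F^{A'}T_c$ is a linear combination of $\rho^{2h}$ of the computed sums. So assembling this vector takes $\tilde O(|G|b^{2h})$ further operations. There are at most $4^t$ pairs $A,A'$.

**Running time.** We have $\theta\le1/20$ and $\kappa\le1/400$. The costs for the heavy letters that do not involve $\sigma$ are thus at most $\tilde O(4^t|G|b^{2h}b^{t/20})=O(\lambda^{1.2})$. The others are at most
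$$\tilde O\big(4^t\sigma|G|^{1-g\theta/2}\big)=\tilde O\big(\lambda^{2\kappa+1/2+\delta+(1+\kappa)(1-5\delta)}\big)=\tilde O(\lambda^{3/2-2\delta}).$$

It remains to account for the arithmetic. Once the support of $S$ is fixed, $F_b=S+YZ$ is a polynomial system with algebraic coefficients. By the Nullstellensatz it has an algebraic solution. So all constants can be taken from one fixed number field and built into the algorithm. Every intermediate value is a sum of $\lambda^{O(1)}$ products of $O(\log\lambda)$ fixed constants. It therefore has an exact representation with $O(\log\lambda)$ bits, and each operation takes polylogarithmic time. The theorem follows with $\beta=1/2-\delta$. ∎

**Corollary 3.3.** There is a constant $\gamma\in(0,1/2)$ such that, in the notation of Fact 2.1, all values $\min(H(e),k)$ can be computed in $\tilde O(N(1+k^\gamma))$ time.

*Proof.* Use the better of Theorem 3.2 and Fact 2.1(a). For $\gamma=2\beta/(1+2\beta)$ we have
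$$\min(\lambda^\beta,k/\sqrt\lambda)\le(\lambda^\beta)^{1-\gamma}(k/\sqrt\lambda)^\gamma=k^\gamma.\qquad∎$$

## 4 Matching Regular Patterns with Mismatches

In Sections 4.1–4.3 we assume $p\le\Delta$. For $p>\Delta$, one uses the algorithm of [GMS21].

### 4.1 An efficient solution for all inputs

Let $H_i(e)=d_{\mathtt{HAM}}(u_i,w[e-\lambda_i+1:e])$. Let $f_i(e)$ be the least number of mismatches with which $u_1,\dots,u_i$ can be aligned, in order and without overlaps, inside $w[1:e]$. We cap this value at $\Delta+1$, and also use $\Delta+1$ when no alignment exists. Then $f_0=0$, and $f_i(e)=\Delta+1$ for $e<\lambda_i$. For $e\ge\lambda_i$,
$$f_i(e)=\min\big(f_i(e-1),\;f_{i-1}(e-\lambda_i)+H_i(e)\big).\tag{1}$$
The answer is determined by $f_M(n)$. We call $(f_i(e))_i$ the *column* $e$.

The values $f_i(e)$ are non-increasing in $e$ and non-decreasing in $i$. Hence the *budgets* $\tau_i(e)=f_i(e)-f_{i-1}(e)$ are non-negative, and $\sum_i\tau_i(e)\le\Delta+1$.

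**Lemma 4.1.** Let $e'>e$ and $e'\ge\lambda_i$, and suppose that $f_{i-1}(e'-\lambda_i)\ge f_{i-1}(e)$. Then equation (1) for $f_i(e')$ remains true when $H_i(e')$ is replaced by $\min(H_i(e'),\tau_i(e))$.

*Proof.* Only the case $H_i(e')>\tau_i(e)$ matters. Both before and after the replacement, the second term of the minimum is at least $f_{i-1}(e)+\tau_i(e)=f_i(e)\ge f_i(e'-1)$. ∎

**Lemma 4.2.** Summing over all $i\in[M]$ and all $j\ge0$ with $j\lambda_i<n$, we have
$$\sum_{i,j}\lambda_i\le2nM\qquad\text{and}\qquad\sum_{i,j}\lambda_i\,\tau_i(j\lambda_i)\le2n(\Delta+1).$$

*Proof.* The first sum is at most $\sum_i(n+\lambda_i)$. For the second, fix $i$. Compare $f_i(j\lambda_i)$, for $j\ge1$, with the values of $f_i$ at the $\lambda_i$ positions ending at $j\lambda_i$. Compare $f_{i-1}(j\lambda_i)$ with the values of $f_{i-1}$ at the at most $\lambda_i$ positions following $j\lambda_i$. Monotonicity gives
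$$\sum_j\lambda_if_i(j\lambda_i)\le\lambda_i(\Delta+1)+\sum_{e=1}^nf_i(e),\qquad\sum_j\lambda_if_{i-1}(j\lambda_i)\ge\sum_{e=1}^nf_{i-1}(e).$$
Subtract and sum over $i$. The claim follows from $\sum_i\lambda_i\le n$ and $\sum_i\tau_i(e)\le\Delta+1$. ∎

We can now prove the main result.

**Theorem 4.3.** $\mathtt{MisMatch}_{\mathtt{Reg}}$ can be solved in $\tilde O(np^{1-\gamma}\Delta^\gamma)$ time, with $\gamma<1/2$ as in Corollary 3.3. It can be solved by a combinatorial algorithm in $\tilde O(n\sqrt{p\Delta})$ time.

*Proof.* Compute the columns from left to right. After column $e=j\lambda_i<n$ is complete, make a *call* for the piece $u_i$. This call computes $\min(H_i(e'),\tau_i(e))$ for all valid end positions $e<e'\le e+\lambda_i$. For these positions $e'-\lambda_i\le e$, so by Lemma 4.1 the computed values suffice for (1).

A call reads a factor of $w$ of length at most $2\lambda_i$. By Corollary 3.3 it takes $\tilde O(\lambda_i(1+\tau_i(e)^\gamma))$ time. Hölder's inequality and Lemma 4.2 give
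$$\sum_{i,j}\lambda_i\tau_i(j\lambda_i)^\gamma\le(2nM)^{1-\gamma}\big(2n(\Delta+1)\big)^\gamma.$$
All remaining work takes $\tilde O(nM)$ time.

For the combinatorial algorithm, use Fact 2.1(a) with $k=\min(\tau_i(e),\lambda_i)$. A call then costs $\tilde O(\lambda_i(1+\sqrt{\tau_i(e)}))$, and the same calculation applies with exponent $1/2$. ∎

With Fact 2.1(a), a call for a piece of length $\lambda_i\ge L$ also costs at most $\tilde O(\lambda_i+\lambda_i\tau_i(e)/\sqrt L)$. By Lemma 4.2, all calls for pieces of length at least $L$ therefore take time
$$\tilde O\big(np+n\Delta/\sqrt L\big).\tag{2}$$
The next two algorithms keep these calls and process the shorter pieces together.

### 4.2 An optimal solution for many variables

**Theorem 4.4.** Let $\mu$ be as in Fact 2.2(b). For every $\varepsilon>0$, $\mathtt{MisMatch}_{\mathtt{Reg}}$ can be solved in $\tilde O(np^{1+\varepsilon}+n\Delta/p^{\mu/2})$ time. For $\mu=1/2$ and $p\ge\Delta^{4/5}$, this is $\tilde O(np^{1+\varepsilon})$.

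*Proof.* Let $L$ be the largest power of two not exceeding $p^\mu$. By (2), it suffices to precompute all $H_i(e)$ for the pieces of length at most $L$.

For each power of two $\lambda\le L$, consider the pieces with $\lambda/2<\lambda_i\le\lambda$. There are at most $x=\min(p,\lceil2n/\lambda\rceil)$ of them. Call a letter heavy if it occurs more than $p$ times in these pieces altogether. The matches of the other letters are enumerated in $O(np)$ time. The number of heavy letters is at most $x\lambda/p\le xp^{\mu-1}\le x^\mu$.

Cut $w$ into $y=\lceil n/\lambda\rceil\ge x/2$ factors $w_j$ of length at most $\lambda$. Form two matrices of polynomials, where $c$ ranges over the heavy letters:
$$W_{j,c}=\sum_{w_j[r]=c}X^r,\qquad U_{c,i}=\sum_{u_i[r]=c}X^{\lambda_i-r}.$$
The coefficients of $(WU)_{j,i}$ count the heavy matches between $u_i$ and $w_j$ at every shift. Adding them at the appropriate offsets gives the counts for $w$.

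The product $WU$ splits into $O(y/x)$ products of the shape in Fact 2.2(b). Each operation on polynomials takes $\tilde O(\lambda)$ time by the FFT. The total is $\tilde O(y\lambda x^{1+\varepsilon})=\tilde O(np^{1+\varepsilon})$. ∎

### 4.3 A faster solution for long words

In a long word, the same matrix is applied to many sparse vectors. The next lemma exploits this. The matrix $I_N\otimes B$ is block diagonal, with $N$ copies of $B$.

**Lemma 4.5.** Fix a rational $\psi\ge1$ and $\varepsilon>0$. Let $B$ be a 0/1 matrix with $K$ rows and at most $K^{1/\psi^2}$ columns, and let $1\le Q\le K^{1/\psi^2}$. In $K^{O(1)}$ time we can compute $N=K^{O(1)}$ and integer matrices $S,E$, with $O(\log K)$-bit entries, such that:

- $I_N\otimes B=SE$;
- every row of $S$ has $O(QK^\varepsilon)$ nonzero entries;
- $E$ has $O(NK^{1+\varepsilon}/Q^{\psi-1})$ rows.

*Proof.* Fix an integer $q\ge2$ such that $\ell=q^\psi$ and $k=q^{\psi^2}$ are integers and $k^\varepsilon\ge4$. Let $t$ be minimal with $k^t\ge K$, so that $4^t=O(K^\varepsilon)$. Pad $B$ with zeros, and index its rows by $[k]^t$ and its columns by $[q]^t$.

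**Indexing the copies.** Let $I$ and $J$ range over $t\times\ell$ arrays with entries in $[q]$ and $[k]$, respectively. For $r\in[\ell]^t$, put $I[r]=(I_{d,r_d})_{d\in[t]}$, and let $I\setminus r$ be the array $I$ with these entries erased. We use the same notation for $J$.

Index the copies of $B$ by the triples $(r,I\setminus r,J\setminus r)$, so that $N=\ell^t(qk)^{(\ell-1)t}$. The columns of $I_N\otimes B$ are then indexed by $(r,I,J\setminus r)$, and its rows by $(r,I\setminus r,J)$.

Let $x$ be an input vector. For $s,v\in[\ell]^t$, write $x_s$ for its entry at $(s,I,J\setminus s)$, and put $y_v=B(J[v],I[v])$. We will use two facts:

- $x_s$ does not depend on $J[s]$;
- $y_v$ depends only on $I[v]$ and $J[v]$.

The entry of $(I_N\otimes B)x$ at $(r,I\setminus r,J)$ is $\sum_{I[r]}x_ry_r$.

**Inclusion–exclusion.** Using brackets for indicators, $[s=v=r]=\prod_d(1-[v_d\ne r_d])(1-[s_d\ne v_d])$. Expanding this product gives
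$$\sum_{I[r]}x_ry_r=\sum_{A,C\subseteq[t]}(-1)^{t-|A|+|C|}z_{A,C},$$
$$z_{A,C}=\sum_{I[r]}\sum_{s,v}x_sy_v\prod_{d\notin A}[v_d\ne r_d]\prod_{d\in C}[s_d\ne v_d].$$

Fix $(A,C)$. Take a chain of pairs of sets from $(\emptyset,\emptyset)$ through $(A,C)$ to $([t],[t])$, adding one element at a time. Let $(A',C')$ be its first pair with $W:=q^{|A'|}\ell^{|C'|}\ge Q$. This pair exists because $Q\le q^t$, and it satisfies $W\le\ell Q$.

Split $z_{A,C}$ into $W$ *partial sums* by fixing $I_{d,r_d}$ for $d\in A'$ and $s_d$ for $d\in C'$. The *key* of a partial sum consists of $(r,I\setminus r,J)$ and these fixed values, with two omissions:

- for $d\in A'$ we omit $r_d$, keeping only the now complete row $d$ of $I$;
- for $d\in C'$ we omit $J_{d,s_d}$.

Over all output entries, the number of keys is
$$Nk^t(q/\ell)^{|A'|}(\ell/k)^{|C'|}=Nk^t/W^{\psi-1}.$$
We claim that each partial sum is an integer multiple of a linear form in $x$ that depends only on $(A,C)$ and the key. By the choice of the chain, there are two cases.

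*Case 1: $A'\subseteq A$ and $C'\subseteq C$.* For $d\in A'$, the value $r_d$ occurs in no constraint and is not needed to specify the summation. For $d\in C'$, the factor $x_s$ does not depend on $J_{d,s_d}$. Neither does $y_v$, because $v_d\ne s_d$. So the partial sum itself depends only on the key.

*Case 2: $A'\supseteq A$ and $C'\supseteq C$.* We still sum over $I_{d,r_d}$ for $d\notin A'$. These entries do not affect $y_v$, because $v_d\ne r_d$ for such $d$. We also sum over $s_d$ for $d\notin C'$, and these values occur in no constraint. Hence the partial sum factors as $(\sum x_s)(\sum_vy_v)$. The first factor runs over the entries just listed and depends only on the key. The second runs over the admissible $v$ and is an integer independent of $x$.

This proves the claim. Let $E$ have one row for each pair $(A,C)$ and each key, containing the corresponding linear form. Each output entry is an integer combination of at most $4^t\ell Q$ entries of $Ex$, and its coefficients form a row of $S$. All index sets and entries have size $K^{O(1)}$, so both matrices can be constructed directly. Finally, delete the rows of $S$ and the columns of $E$ that come from the padding. ∎

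Fix $\varepsilon\in(0,1)$. If $p\le\sqrt\Delta$, choose a rational $a\in[0,1/2]$ with $p\le\Delta^a\le p\Delta^\varepsilon$, from a finite set depending only on $\varepsilon$. Otherwise put $a=1/2$. Define
$$\chi=\frac{5+a}{11},\qquad Q=\Delta^\chi,\qquad\sigma=\lceil\Delta/Q\rceil,\qquad L=\sigma^2.$$

**Lemma 4.6.** There is a constant $c_0$, depending only on $\varepsilon$, with the following property. Suppose we are given at most $p$ pieces $u_i$ of length at most $L$, integers $\tau_i\ge0$ with $\sum_i\tau_i\le\Delta+1$, and a word $v$ with $|v|\ge\Delta^{c_0}$. Then all values $\min(H_i(e),\tau_i)$, taken with respect to $v$, can be computed in $\tilde O(|v|(p+Q)\Delta^{3\varepsilon})$ time.

*Proof.* Pieces with $\tau_i=0$ need no work. Call $u_i$ *periodic* if, for some $\pi_i\in[\tau_i]$, at most $4\tau_i$ positions $j\le\lambda_i-\pi_i$ satisfy $u_i[j]\ne u_i[j+\pi_i]$. We test this directly in $\Delta^{O(1)}$ time.

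**Non-periodic pieces.** Any two positions with $H_i(e)\le2\tau_i$ are more than $\tau_i$ apart. Otherwise, the triangle inequality on their overlap would make $u_i$ periodic. So Fact 2.1(b) yields $O(|v|/\tau_i)$ positions with $\tilde H_i(e)\le2\tau_i$, and these include all positions with $H_i(e)\le\tau_i$. We check them with Fact 2.1(c). This takes $\tilde O(|v|)$ time per piece.

**Periodic pieces, light letters.** Put $U_{i,c}=\sum_{u_i[j]=c}X^{\lambda_i-j}$ and $V_c=\sum_{v[e]=c}X^e$. The coefficient of $X^e$ in $U_{i,c}V_c$ counts the matches of the letter $c$ at end position $e$.

For fixed $i$, the polynomials $(1-X^{\pi_i})U_{i,c}$ have at most $2\pi_i+8\tau_i\le10\tau_i$ nonzero coefficients altogether. Over all periodic pieces there are thus at most $20\Delta$. Call $c$ heavy if it accounts for more than $20Q$ of them, and light otherwise. At most $\sigma$ letters are heavy.

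Compute $\sum_{c\text{ light}}(1-X^{\pi_i})U_{i,c}V_c$ for all $i$ term by term, and then divide by $1-X^{\pi_i}$. This takes $O(|v|(Q+p))$ time.

**Periodic pieces, heavy letters.** Split the end positions into intervals of length $L$. The alignments ending in one interval lie in a window of $2L$ positions. Encode the window by a row vector indexed by pairs (position, heavy letter). After padding, this vector has $K=2L\sigma=O(\Delta^2)$ entries, of which at most $2L$ are nonzero. The required counts are its product with a 0/1 matrix $B$ that has at most $pL$ columns and is the same for all windows.

If $p\le\sqrt\Delta$, apply Lemma 4.5 with $\psi=(1-\chi)/\chi=(6-a)/(5+a)$. To check its hypotheses, note that $\sigma\ge\Delta^{1-\chi}$, and so
$$pL\le\sigma^{2+a/(1-\chi)}=\sigma^{(12+9a)/(6-a)}\le\sigma^{3/\psi^2}\le K^{1/\psi^2}.$$
The middle inequality follows from $(6-a)(4+3a)\le(5+a)^2$, which is equivalent to $(2a-1)^2\ge0$. Also $Q\le\Delta\le L\le K^{1/\psi^2}$. Finally, $K/Q^{\psi-1}=O(LQ)$.

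If $p>\sqrt\Delta$, take $N=1$, $S=I_K$ and $E=B$; now $K=O(LQ)$.

In both cases $S$ has $O(Q\Delta^{2\varepsilon})$ nonzero entries per row. Both dimensions of $E$ are bounded by a number
$$z=O\big(NL(p+Q)\Delta^{2\varepsilon}\big)\le\Delta^{O(1)}.$$

Concatenate the window vectors in groups of $N$, obtaining $y=O(|v|/(NL))$ sparse vectors. Multiplying all of them by $S$ takes $O(yz)$ operations. We then multiply the resulting $y$ rows by $E$. Choose a constant $\eta>0$ with $z^\eta\le\Delta^\varepsilon$, and take $\nu$ from Fact 2.2(a). Choose $c_0$ so that $y\ge z^\nu$ and $\Delta^{c_0}$ dominates all preprocessing. The multiplication then takes $O(yz^{1+\eta})=O(|v|(p+Q)\Delta^{3\varepsilon})$ operations on numbers of logarithmic length. ∎

**Theorem 4.7.** For every $\varepsilon>0$ there is a constant $c$ such that $\mathtt{MisMatch}_{\mathtt{Reg}}$ can be solved in time
$$\tilde O\Big((n+\Delta^c)\,\Delta^\varepsilon\big(p+(p\Delta^5)^{1/11}\big)\Big).$$
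If $n\ge\Delta^c$ and $p\ge\sqrt\Delta$, this is $\tilde O(np^{1+2\varepsilon})$.

*Proof.* Compute the columns from left to right. By (2), the pieces longer than $L$ cost $\tilde O(n(p+Q))$.

The other pieces are processed in *phases*. A phase starting at column $e$ uses Lemma 4.6 to compute $\min(H_i(e'),\tau_i(e))$ for the next $\Lambda=\lceil\Delta^{c_0}\rceil$ end positions $e'$. If necessary, we pad $w$ with a fresh letter. The phase ends after $\Lambda$ columns, or as soon as we have computed a column different from column $e$. The next phase starts at the last computed column.

Whenever a phase computes column $e'$, column $e'-1$ equals column $e$. Thus
$$f_{i-1}(e'-\lambda_i)\ge f_{i-1}(e'-1)=f_{i-1}(e),$$
and Lemma 4.1 shows that column $e'$ is correct.

Each $f_i$ decreases at most $\Delta+1$ times. So there are $O(n/\Lambda+\Delta^2)$ phases, each costing $\tilde O(\Lambda(p+Q)\Delta^{3\varepsilon})$. Since $Q\le\Delta^\varepsilon(p\Delta^5)^{1/11}$, the bound follows with $c=c_0+2$, after rescaling $\varepsilon$. For $p\ge\sqrt\Delta$ we have $(p\Delta^5)^{1/11}\le p$ and $\Delta^\varepsilon\le p^{2\varepsilon}$. ∎

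**Remark 4.8.** Our algorithms compute $\min(\Delta+1,d_{\mathtt{HAM}}(\alpha,w))$. Trying $\Delta=1,2,4,\dots$, and using [GMS21] while $\Delta<p$, gives the same bounds for $\mathtt{MinMisMatch}_{\mathtt{Reg}}$, with $\Delta=\max(p,d_{\mathtt{HAM}}(\alpha,w))$.

### 4.4 Lower bounds

We use three standard hypotheses. Each is asserted for every $\varepsilon>0$.

- **OV** (implied by SETH [Wil05]). Given two sets of $N$ vectors in $\{0,1\}^d$, one cannot detect an orthogonal pair in $N^{2-\varepsilon}d^{O(1)}$ time.
- **$k$-Clique** (see [ABV18]). For no $k\ge3$ can a $k$-clique in an $N$-vertex graph be detected in $O(N^{\omega k/3-\varepsilon})$ time.
- **Combinatorial $k$-Clique** (see [ABV18]). For no $k\ge3$ can a combinatorial algorithm do this in $O(N^{k-\varepsilon})$ time.

One construction serves for all three.

**Lemma 4.9.** Let $U,V$ be nonempty lists of vectors in $\{0,1\}^h$, let $\theta\in\{0,\dots,h\}$, and put $q=\lceil|U|/h\rceil$. For every $n\ge12(qh^2+h|V|)$, we can construct in $O(n)$ time an instance of $\mathtt{MisMatch}_{\mathtt{Reg}}$ with $|w|=n$, $p=q+1$ and $\Delta=qh^2-1$. This instance is positive if and only if some vector of $U$ and some vector of $V$ have inner product greater than $\theta$.

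*Proof.* The terminal letters are $1,\dots,h$, the primed letters $1',\dots,\theta'$, and two fillers $\#$ and $\diamond$. Pad $U$ with zero vectors and name its elements $a_{i,r}$, for $i\in[q]$ and $0\le r<h$. Let $V=(b_1,\dots,b_{|V|})$.

**Vector gadgets.** The word $A(a)$ has length $h$. Its $c$-th letter is $c$ if $a[c]=1$, and $\#$ otherwise. The word $B(b)$ is defined in the same way with $\diamond$ in place of $\#$, and is followed by one extra $\diamond$.

**Fallback gadget.** Put $R=1'\cdots\theta'$ and $Z=\diamond^{h^2}R$. Let $\lambda=|Z|=h^2+\theta$.

**Final assemblage.** The pieces are $u_i=A(a_{i,0})\cdots A(a_{i,h-1})R$, for $i\in[q]$. The word is
$$w=Z^q\,\diamond^\lambda\,B(b_1)\cdots B(b_{|V|})\,\diamond^\lambda\,Z^q,$$
padded with $\diamond$ to length $n$.

**Correctness.** Fillers never match. No factor of $w$ of length $\lambda$ contains both a primed letter and a letter of $[h]$. So a piece that matches a primed letter has at most $\theta$ matches.

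Any other match aligns the start of some $A(a_{i,r})$ with the start of some $B(b_j)$. If the piece starts at offset $s$ from the start of $B(b_1)$, this means $s+rh=(j-1)(h+1)$. Then $r\equiv s\pmod{h+1}$, so $s$ determines both $r$ and $j$. The piece then has exactly $\langle a_{i,r},b_j\rangle$ matches.

If no inner product exceeds $\theta$, every piece therefore has at least $h^2$ mismatches, and the instance is negative.

Conversely, suppose $\langle a_{i,r},b_j\rangle>\theta$. Align $A(a_{i,r})$ with the start of $B(b_j)$; this keeps $u_i$ between the two factors $Z^q$. Align the earlier pieces with copies of $Z$ on the left, and the later pieces with copies on the right. Now $u_i$ has fewer than $h^2$ mismatches, and every other piece has exactly $h^2$. ∎

**Theorem 4.10.** Fix $0\le a\le b\le1$ with $b>0$, and fix $\varepsilon>0$. Consider $\mathtt{MisMatch}_{\mathtt{Reg}}$ restricted to $p\le n^a+1$ and $\Delta\le n^b$.

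- (i) If $a>0$, then under OV no algorithm runs in $O(n^{1+a-\varepsilon})$ time.
- (ii) Under Combinatorial $k$-Clique, no combinatorial algorithm runs in $O(n^{1+(a+b)/2-\varepsilon})$ time.
- (iii) If $b=1$ and $\omega>2$, then under $k$-Clique no algorithm runs in $O(n^{\omega/2-\varepsilon})$ time, even for two variables.

*Proof.* (i) We may assume $\varepsilon<a$. Take an OV instance. Encode the bits of the first set by $0\mapsto10$ and $1\mapsto01$, and those of the second set by $0\mapsto11$ and $1\mapsto10$. Two encoded vectors have inner product greater than $d-1$ exactly when the original vectors are orthogonal.

Split the first set into $O(N^{1-a})$ groups of size at most $\lceil N^a\rceil$. Apply Lemma 4.9 to each group and the whole second set, with $h=2d$ and $\theta=d-1$. Since $qh^2=O(N^ad^2)$, we can choose $n=Nd^{O(1)}$ with $qh^2\le n^a$. The assumed algorithm would then solve OV in $N^{2-\varepsilon}d^{O(1)}$ time.

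(ii) By slightly decreasing $a$ and $\varepsilon$, we may assume $a<b$ and $\varepsilon<(a+b)/2$. For a large constant integer $t$, put
$$y=\lfloor t(b-a)/2\rfloor,\qquad k_1=y+\lfloor ta\rfloor,\qquad k_2=t-y,\qquad k_3=y-1.$$
Then $k=k_1+k_2+k_3\ge t(1+(a+b)/2)-3$.

Given a graph on $N\ge k$ vertices, let $U$ contain a vector for each $k_1$-clique $X$, and let $V$ contain a vector for each $k_2$-clique $Y$. If either list is empty, there is no $k$-clique. Put $W=N^{k_3}$. The vectors have $h=W(N+1)$ coordinates, of two kinds.

- There is one coordinate for each $k_3$-clique $C$, padded with zeros to $W$ coordinates. The vector of $X$ has a $1$ there if every vertex of $X$ is adjacent to every vertex of $C$, and likewise for $Y$.
- There are $W$ coordinates for each vertex $v$. The vector of $X$ has ones there if $v\in X$. The vector of $Y$ has ones there if $v$ is adjacent to every vertex of $Y$.

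The inner product exceeds $\theta=k_1W$ exactly when $X$, $Y$ and some $C$ together form a $k$-clique.

Since $N^y\le h\le2N^y$, we have $q\le N^{\lfloor ta\rfloor}$, $qh^2\le4N^{tb}$ and $h|V|\le2N^t$. So Lemma 4.9 gives, in $O(N^t)$ time, an instance with $n=\Theta(N^t)$, $p\le n^a+1$ and $\Delta\le n^b$. The assumed algorithm would detect $k$-cliques in $O(N^{k+3-t\varepsilon})$ time. For large $t$ this is a contradiction.

(iii) We may assume $\varepsilon<\omega/2-1$. Use the same reduction with $a=0$ and $b=1$. Then $q=1$ and $k\ge3t/2-3$. We would detect $k$-cliques in $O(N^{\omega k/3+\omega-t\varepsilon})$ time, again a contradiction for large $t$. ∎
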